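\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Pl}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cd}{\,\cdot\,}

\begin{document}

\title[Wave systems without rotational symmetry]
{Global existence for quadratic wave systems without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In this paper we show that small data global existence for quadratic
quasilinear wave systems in dimensions $n\ge4$ does not depend on
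rotational symmetry. The system may have several anisotropic light cones,
which may cross or touch. The nonlinearity may depend on $(t,x)$, and an
obstacle may be present. In three dimensions we show that solutions of
anisotropic systems live longer than any power of the inverse size of the
data.

Let $\K\subset\{|x|<1\}$ be a compact obstacle with smooth boundary,
possibly empty, and put $\Omega=\R^n\backslash\K$. We study
\begin{equation}\label{1.1}
\begin{cases}
\Box u=Q(t,x,u',u''),\quad (t,x)\in\R_+\times\Omega,\\
u(0,\cd)=f,\quad \partial_tu(0,\cd)=g,\\
u(t,\cd)|_{\partial\K}=0,
\end{cases}
\end{equation}
where $u$ takes values in $\R^p$, $u'=(\partial_tu,\nabla_xu)$, and
$$\Box=\partial_t^2-\sum_{j,k=1}^nA^{jk}\partial_j\partial_k .$$
The $A^{jk}$ are constant real matrices with $(A^{jk})^T=A^{kj}$ and
$\sum z_j\cdot A^{jk}z_k\ge c\sum|z_j|^2$ for all $z_j\in\R^p$. We impose
the usual curvature condition under which free waves decay like
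$t^{-(n-1)/2}$.

\medskip
\noindent{\bf Hypothesis A.} {\em There is a finite decomposition
$$\sum A^{jk}\xi_j\xi_k=\sum_I\Lambda_I(\xi)^2\,\Pi_I(\xi),\qquad\xi\ne0.$$
The $\Pi_I$ are mutually orthogonal projections whose sum is the identity,
and they are smooth, even and homogeneous of degree $0$. Each $\Lambda_I$
is positive, smooth, even and homogeneous of degree $1$, and its Hessian
has rank $n-1$.}
\medskip

Nothing is assumed about the relative position of the surfaces
$\{\Lambda_I=1\}$. The basic example is the diagonal system
\begin{equation}\label{1.2}
(\Box u)^I=\partial_t^2u^I-\sum_{j,k}g_I^{jk}\partial_j\partial_ku^I,
\qquad 1\le I\le p,
\end{equation}
with arbitrary positive definite matrices $g_I$. Hypothesis A also holds
for all small perturbations, diagonal or not, of an isotropic diagonal
system with distinct speeds. It therefore covers an open set of operators.

With $\partial_0=\partial_t$, the nonlinearity has the form
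\begin{equation}\label{1.3}
Q=\sum_{j,k=0}^n\gamma^{jk}(t,x,u')\partial_j\partial_ku+B(t,x,u'),
\qquad \gamma^{jk}=\gamma^{kj}=(\gamma^{jk})^T.
\end{equation}
The functions $\gamma^{jk}$ and $B$ are smooth, they and all their
derivatives are bounded on $\R_+\times\overline\Omega\times\{|u'|\le1\}$,
and $\gamma^{jk}=O(|u'|)$, $B=O(|u'|^2)$. For instance, the coefficients
may be periodic in $t$ or $x$.

If $\K\ne\emptyset$, we need integrable decay of local energy. Any finite
loss of regularity is allowed.

\medskip
\noindent{\bf Hypothesis B.} {\em There are $\sigma>1$ and an integer
$\ell\ge0$ with the following property. If $z$ is smooth, vanishes on
$\partial\K$ and for $t\le0$, and $\Box z=0$ for $|x|>3$, then}
\begin{equation}\label{1.4}
\|z'(t,\cd)\|_{L^2(|x|<5)}\le C\sum_{|\alpha|\le\ell}\int_0^t
\la t-s\ra^{-\sigma}\|\partial^\alpha\Box z(s,\cd)\|_2\,ds .
\end{equation}

For \eqref{1.2} this holds with $\sigma=n-1$ and $\ell=0$ whenever each of
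the obstacles $g_I^{-1/2}\K$ is nontrapping, by Duhamel's principle and the
decay estimates of Melrose \cite{Mel} and Ralston \cite{Ral} (see
\cite[(1.7)]{MS}). In particular, if $\K$ is strictly star-shaped, it holds
for every choice of the $g_I$. We fix
$$\delta=\min(1/20,\sigma-1),\qquad \kappa=\delta/3,$$
with $\delta=1/20$ and $\ell=0$ if $\K=\emptyset$.

The equation determines each $\partial_t^ku(0,\cd)$ from $(f,g)$. The data
are called compatible if all of these functions vanish on $\partial\K$;
see \cite{KSS}. Our main result is the following.

\begin{theorem}\label{thm1}
Let $n\ge4$. Assume Hypothesis A and, if $\K\neq\emptyset$, Hypothesis B.
There are $N$ and $\eps_0>0$ so that if $f,g\in H^\infty(\Omega)$ are
compatible and
\begin{equation}\label{1.5}
\|f\|_{H^{N+1}}+\|g\|_{H^N}+\|\la x\ra^2\nabla f\|_2+\|\la x\ra^2g\|_2
\le\eps\le\eps_0,
\end{equation}
then \eqref{1.1} has a unique global smooth solution. It satisfies
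$$\sum_{|\alpha|\le N}\|\partial^\alpha u'(t,\cd)\|_2
+\la t\ra^{3/4}\|u'(t,\cd)\|_4+\la t\ra^{1+\delta}\|u'(t,\cd)\|_\infty
\le C\eps,$$
and there is a finite energy solution $u_+$ of the linear problem with
$\|(u-u_+)'(t,\cd)\|_2\le C\eps^2\la t\ra^{-1/2}$.
\end{theorem}

The range $n\ge4$ is optimal, by the blow-up theorem of John \cite{J}. In
three dimensions we prove the following.

\begin{theorem}\label{thm2}
Let $n=3$ and $\K=\emptyset$. Assume Hypothesis A, and suppose that $Q$
does not depend on $(t,x)$. Let $f,g\in C_0^\infty(\R^3)$ and $M>0$. Then
for all sufficiently small $\eps>0$, the solution with data
$(\eps f,\eps g)$ exists and is smooth for $0\le t\le\eps^{-M}$.
\end{theorem}

Global existence for quadratic nonlinearities was first proved for $n\ge6$
by Klainerman \cite{K80}. The arguments of Klainerman-Ponce \cite{KP} and
Shatah \cite{Sh} for this range use only $L^p$-$L^q$ decay and need no
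symmetry. Shibata-Tsutsumi \cite{ST} treated obstacles in the same range.
The optimal range $n\ge4$ is due to Klainerman \cite{K85}, and the lifespan
$\exp(c/\eps)$ for $n=3$ to John-Klainerman \cite{JK}. These results rest on
vector fields that commute with the equation.

Later work reduced the number of fields. Klainerman-Sideris \cite{KS} and
Hidano \cite{Hi} did without the Lorentz boosts, which admits
\eqref{1.2} with $g_I=c_I^2\,\mathrm{Id}$. For such systems, Metcalfe-Sogge
\cite{MS} proved global existence outside nontrapping obstacles for
$n\ge4$. Their theorem is our starting point, and for compactly supported
data it is a special case of Theorem \ref{thm1}. In \cite{MS2} they also
removed the scaling field when the obstacle is star-shaped.

These proofs all commute the equation with rotations. For general $g_I$, no
rotation commutes with \eqref{1.2}. The same difficulty is familiar from
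crystal optics (see Liess \cite{L}). Anderson \cite{A} overcame it for a
cubic anisotropic system in two dimensions, using the scaling field,
bilinear energy estimates, and the geometry of intersecting light cones. As
far as we know, Theorem \ref{thm1} for $n=4,5$ and Theorem \ref{thm2} are
new even for \eqref{1.2} with two components, constant coefficients and no
obstacle. We do not reach the lifespan $\exp(c/\eps)$ in Theorem
\ref{thm2}, and Hypothesis A excludes the conical points of biaxial
crystals.

Let us describe the new argument when $n=4$. Cut the forcing term into
dyadic pieces in time. The wave created at time $T$ has energy norm about
$T^{-1/2}$. It is created in a ball of radius $O(T)$, so an angular
derivative adapted to its own light cone costs a factor $T$. The solution
thus has almost half an angular derivative, although nothing has been
commuted with the nonlinear equation. This is far too little for a Sobolev
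inequality, but it is what a trace inequality needs, and the pointwise size
of the solution is governed by the trace of $|u'|^2$ on backward light
cones. The trace inequality degenerates where a backward cone is tangent to
an outgoing front. Because a sum of two norms is convex, this set is small
for every pair of cones, and on it an $L^4$ bound suffices.

The weight $x-t\nabla\Lambda(D)$ that we use is standard in the method of
space-time resonances (see Pusateri-Shatah \cite{PS}). The use of a convex
function to build a multiplier goes back to Morawetz \cite{Mo}. The cutoff
argument near the obstacle is that of Smith-Sogge \cite{SS} and \cite{MS}.

Energy and Sobolev-type estimates are collected in \S2 and \S3. The main
estimate is proved in \S4 and carried over to the exterior domain in \S5.
Theorems \ref{thm1} and \ref{thm2} are proved in \S6 and \S7.

\section{Energy Estimates}

We write $\partial=(\partial_t,\nabla_x)$, $D=-i\nabla_x$ and
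$\E_N(t)=\sum_{|\alpha|\le N}\|\partial^\alpha u'(t,\cd)\|_2$. Constants
never depend on the length $T_*$ of the time interval.

We use the standard local theory, which relies only on the energy method
(see \cite{DH}, \cite[\S9]{KSS}, \cite[Theorem 6.1]{MS}). If $N$ is large
and $\eps$ is small, then \eqref{1.1} has a unique solution on $[0,2]$ with
all derivatives in $C_tL^2_x$, and $\|u(t,\cd)\|_2+\E_N(t)\le C\eps$ there.
The solution continues in this class as long as $\E_N$ stays below a fixed
small constant.

\begin{lemma}\label{energy}
Let $u$ solve \eqref{1.1} on $[0,T_*]$, $T_*\ge2$, with data as in
\eqref{1.5}. Suppose that
\begin{equation}\label{2.1}
\E_N(t)\le\eps^{3/4},\qquad |u'|+|u''|\le\eps^{1/2}\la t\ra^{-1-\delta}.
\end{equation}
If $\eps$ is small, then $\E_N(t)\le C\eps$. Moreover, for some $c_1\ge3$
depending only on $\Box$,
\begin{equation}\label{2.2}
\bigl\|\,|u'|+|u|/|x|\,\bigr\|_{L^2(|x|>2c_1t)}\le C\eps t^{-2},
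\qquad 1\le t\le T_*.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Box_\gamma=\Box-\sum\gamma^{jk}\partial_j\partial_k$ and
$\E=\sup_t\E_N(t)$. The first derivatives of $\gamma(t,x,u'(t,x))$ are
$O(|u'|+|u''|)$, so they are integrable in time. For $m\le N$, the function
$\partial_t^mu$ vanishes on $\partial\K$ and
$$\Box_\gamma\partial_t^mu
=\sum[\partial_t^m,\gamma^{jk}]\partial_j\partial_ku+\partial_t^mB.$$
By the Moser inequalities on the space-time slab $[t-1,t]\times\Omega$, the
$L^2$ norm of the right side over this slab is at most
$C\eps^{1/2}\la t\ra^{-1-\delta}\E$. We sum over slabs and apply the energy
inequality for $\Box_\gamma$ to get
$\sum_{m\le N}\|\partial_t^mu'\|_2\le C\eps+C\eps^{1/2}\E$. Elliptic
regularity gives
$$\E_N\le C\sum_{m\le N}\|\partial_t^mu'\|_2
+C\sum_{|\alpha|\le N-1}\|\partial^\alpha Q\|_2
\le C\eps+C\eps^{1/2}\E+C\E^2.$$
Hence $\E\le C\eps$.

Next apply the energy inequality for $\Box_\gamma u=B$ in the region
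$\{(s,y):0\le s\le t,\ |y|>c_1t+c_1s\}$. This region misses the obstacle,
and the lateral flux has a favorable sign if $c_1$ is large. By \eqref{2.1}
and Gronwall's inequality,
$$\|u'(t,\cd)\|_{L^2(|x|>2c_1t)}\le C\|u'(0,\cd)\|_{L^2(|x|>c_1t)}
\le C\eps t^{-2}.$$
Hardy's inequality outside a ball controls $u/|x|$.
\end{proof}

We now turn to functions on $\R\times\R^n$ that vanish for $t\le1$. A
\emph{half-wave of type $J$ with source $H$} is a function
\begin{equation}\label{2.3}
w(t)=m(D)\int_0^te^{-i(t-s)\Lambda_J(D)}H(s)\,ds,
\end{equation}
where the row vector $m(\xi)$ is smooth for $\xi\neq0$ and homogeneous of
degree $0$. If $\Box v=H$, then
\begin{equation}\label{2.4}
v(t)=\sum_J\int_0^t\frac{\sin((t-s)\Lambda_J(D))}{\Lambda_J(D)}\,
\Pi_J(D)H(s)\,ds.
\end{equation}
So for real $H$, each component of $v'$ is a finite sum of half-waves with
source $H$ and their complex conjugates. With $\Lambda=\Lambda_J$ and
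$\J=x-t(\nabla\Lambda)(D)$, we set
$$\|w(t)\|_{*}=\|w\|_2+\|\J\Lambda(D)w\|_2
+t\|(\partial_t+i\Lambda(D))w\|_2.$$

\begin{lemma}\label{halfwave}
Let $w$ be a half-wave with source $H=F+G$, where $G=0$ for $|x|>3$. Then
\begin{equation}\label{2.5}
\|w(t)\|_2\le C\|F\|_{L^1([0,t];L^2)}+C\|G\|_{L^2([0,t];L^2)}.
\end{equation}
Each component of $\J\Lambda(D)w$ is a finite sum of half-waves with sources
$H$, $x_j\partial_kH$ and $t\partial_kH$, $1\le j,k\le n$.
\end{lemma}

\begin{proof}
Only the term $G$ in \eqref{2.5} needs comment. Let $\tilde G$ be the
space-time Fourier transform of $1_{[0,t]}G$. Integration along rays gives
$\int_{\Lambda=\rho}|h|^2\,dS\le C\|h\|_{H^1}^2$ uniformly in $\rho>0$.
Therefore
$$\int|\tilde G(-\Lambda(\xi),\xi)|^2\,d\xi
\le C\int\|\tilde G(-\rho,\cd)\|_{H^1}^2\,d\rho\le C\|G\|^2_{L^2L^2},$$
which is the required bound.

For the second statement, note that $\J$ commutes with
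$\partial_t+i\Lambda(D)$, and that
$$x_j(\Lambda m)(D)H=(\Lambda m)(D)(x_jH)
+i(\partial_{\xi_j}(\Lambda m))(D)H.$$
It remains to use Euler's identity $\Lambda=\sum_k\xi_k\partial_k\Lambda$.
\end{proof}

\section{Sobolev-type Estimates}

By Hypothesis A, each $\Lambda_J$ is a norm whose unit sphere is smooth and
positively curved. The same is then true of the dual norm
$$|x|_J=\sup\{x\cdot\xi:\Lambda_J(\xi)=1\}.$$
The corresponding light cone is $|x|_J=t$. If $\nu_J(x)=\nabla|x|_J$, then
\begin{equation}\label{3.1}
|\nabla\Lambda_J(\xi)|_J=1,\qquad
\nu_J(\nabla\Lambda_J(\xi))=\xi/\Lambda_J(\xi).
\end{equation}
The derivatives tangent to the outgoing fronts $t-|x|_J=\mathrm{const}$ are
$$\bar\partial=\nabla_x+\nu_J(x)\partial_t .$$

\begin{lemma}\label{good}
Let $n\geq3$ and $t\ge1$. For every ball $\mathcal B$ of radius $r$,
\begin{equation}\label{3.2}
\|\bar\partial w\|_2\le Ct^{-1}\|w\|_*,\qquad
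\int_{\mathcal B}|w|^2\,dx\le C\,\frac rt\,\|w\|_2\|w\|_*.
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be a bounded function on $\R^n$ that is smooth near
$\{|y|_J=1\}$, and let $m$ be smooth and homogeneous of degree $0$. We claim
that
\begin{equation}\label{3.3}
\bigl\|\bigl(h(x/t)-h(\nabla\Lambda(D))\bigr)m(D)\Lambda(D)w\bigr\|_2
\le Ct^{-1}\|w\|_* .
\end{equation}
Write $h=h_1+h_2$, with $h_1\in C_0^\infty$ and $h_2=0$ near $\{|y|_J=1\}$.
For $|z|_J=1$ we have $h(y)-h(z)=b(y,z)\cdot(y-z)$, where
$$b(y,z)=\int_0^1\nabla h_1(z+s(y-z))\,ds+h_2(y)\frac{y-z}{|y-z|^2}.$$
All $z$-derivatives of $b$ are bounded uniformly in $y$. Expanding in
spherical harmonics gives
$b(y,\nabla\Lambda(\xi))=\sum_lb_l(y)Y_l(\xi)$, with $Y_l$ homogeneous of
degree $0$ and $\sum_l\|b_l\|_\infty\|Y_l\|_{C^1(S^{n-1})}<\infty$. The
function in \eqref{3.3} equals
$$t^{-1}\sum_lb_l(x/t)\cdot\J\,(Y_lm)(D)\Lambda(D)w .$$
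The operator $[\J,(Y_lm)(D)]\Lambda(D)$ is a multiplier with bounded symbol
$i\Lambda\nabla(Y_lm)$, so \eqref{3.3} follows.

By \eqref{3.1},
$$\bar\partial w=i\bigl(\nu_J(\nabla\Lambda(D))-\nu_J(x/t)\bigr)\Lambda(D)w
+\nu_J(x)(\partial_t+i\Lambda(D))w .$$
Thus \eqref{3.3} gives the first bound in \eqref{3.2}.

Now let $h\in C_0^\infty(\{|y|_J<1/2\})$ equal $1$ near $0$, and take
$m=\xi_j/\Lambda$. Then \eqref{3.3} gives
$\|\nabla(h(x/t)w)\|_2\le Ct^{-1}\|w\|_*$. By Hardy's inequality,
$\|w/|x|\|_2\le Ct^{-1}\|w\|_*$.

The sphere $S_\rho=\{|x|_J=\rho\}$ meets $\mathcal B$ in a set of area
$O(r^{n-1})$, and derivatives of $w$ tangent to $S_\rho$ are bounded by
$|\bar\partial w|$. Apply H\"older's inequality and the embedding
$W^{1,1}\subset L^{(n-1)/(n-2)}$ on $S_\rho$ to $|w|^2$. This gives
$$\int_{\mathcal B\cap S_\rho}|w|^2\,dS\le Cr\int_{S_\rho}
\bigl(\rho^{-1}|w|^2+|w||\bar\partial w|\bigr)\,dS.$$
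Integration in $\rho$ finishes the proof.
\end{proof}

Our estimates lose derivatives. We recover them with the
Landau-Kolmogorov inequality, in the following form. Let $Z$ denote a finite
family of vector fields, and $Z^\alpha$ any product of $|\alpha|$ of them.

\begin{lemma}\label{interp}
Let $\|\cd\|$ be a norm on functions that obeys Minkowski's integral
inequality. Suppose that the backward flows $e^{-sZ}$, $0\le s\le1$, are
uniformly bounded in this norm. Then
$N_j=\sum_{|\alpha|\le j}\|Z^\alpha h\|$ satisfies
$$N_j\le CN_i^{\frac{k-j}{k-i}}N_k^{\frac{j-i}{k-i}},\qquad i<j<k.$$
\end{lemma}

\begin{proof}
Taylor's formula gives $\|Zh\|\le C(s^{-1}\|h\|+s\|Z^2h\|)$ for $0<s\le1$.
Hence $N_j\le C(s^{-1}N_{j-1}+sN_{j+1})$. Taking $s^2=N_{j-1}/N_{j+1}$ gives
$N_j^2\le CN_{j-1}N_{j+1}$, and the lemma follows by iteration.
\end{proof}

\section{$L^2_tL^2_x$ Estimates on Backward Cones}

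In \S\S4--6 we assume $n\ge4$ and put $c_0=4c_1$. For $\tau\ge0$ let
$$W_I(\tau,z)=\la\tau+|z|_I\ra^{-(n-1)/2}\la\tau-|z|_I\ra^{-3/2},
\qquad W=\sum_IW_I .$$

\begin{lemma}\label{kernel}
If $\Box v=H$ in $\R^{1+n}$ and $v$ vanishes for $t\le1$, then
$$|v(t,x)|\le C\sum_{|\alpha|\le2n}\int_0^t\!\int W(t-s,x-y)\,
|\partial_y^\alpha H(s,y)|\,dy\,ds.$$
\end{lemma}

\begin{proof}
By stationary phase, the Fourier transform of a smooth density on
$\{\Lambda_I=1\}$ has the form $\sum_\pm e^{\pm i|z|_I}b_\pm(z)$ for
$|z|\ge1$, where $b_\pm$ are symbols of order $-(n-1)/2$. Consider the kernel
of $\sin(\tau\Lambda_I)\Lambda_I^{-1}\Pi_I(1-\Delta)^{-n}$. After integration
by parts in the radial variable, its part at dyadic frequency $\lambda$ is
bounded by
$$C\lambda^{n-1}\la\lambda\ra^{-2n}\la\lambda(\tau+|z|_I)\ra^{-(n-1)/2}
\la\lambda(\tau-|z|_I)\ra^{-n}.$$
The sum over $\lambda$ is at most
$C\la\tau+|z|_I\ra^{-(n-1)/2}\la\tau-|z|_I\ra^{-(n-1)/2}\le CW_I$. Now use
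\eqref{2.4}.
\end{proof}

For the next two lemmas, fix indices $I,J$, a point $(t,x)$, and numbers
$R,S\ge1$ and $\mu>0$. Put
$$d=\min(R,S),\qquad
\mathcal I=\{s\in[S,2S]:\ R\le1+t-s\le2R\}.$$
The interval $\mathcal I$ has length at most $d$. Define
$$\Psi(y)=|y|_J+|y-x|_I,\qquad
\Sigma_J=\{y\neq0,x:\ |\nabla\Psi(y)|\le\mu\}.$$
The function $\Psi$ is convex. The set $\Sigma_J$ is where the backward cone
of type $I$ from $(t,x)$ is nearly tangent to the outgoing fronts of type
$J$. Away from this set we have a trace inequality.

\begin{lemma}\label{trace}
If $w$ is a smooth half-wave of type $J$, then
$$\int_{\mathcal I}\int_{y\notin\Sigma_J}W_I(t-s,x-y)|w|^2\,dy\,ds
\le\frac{C\,d}{\mu SR^{3/2}}\sup_{s\in\mathcal I}\|w(s)\|_2\|w(s)\|_* .$$
\end{lemma}

\begin{proof}
Let $\varphi=|y-x|_I+s-t$, so that $\bar\partial\varphi=\nabla\Psi$. Set
$$e(y)=\frac{\nabla\Psi}{(|\nabla\Psi|^2+\mu^2)^{1/2}},\qquad
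X=e\cdot\bar\partial .$$
The coefficients of $X$ are bounded and independent of $s$. Since
$\Psi''\ge0$ and $|e|\le1$,
$$\operatorname{div}_{s,y}X=\operatorname{div}e
=\frac{\operatorname{tr}\Psi''-e\cdot\Psi''e}
{(|\nabla\Psi|^2+\mu^2)^{1/2}}\ge0 .$$
Also $X\varphi\ge0$ everywhere, and $X\varphi\ge\mu/2$ outside $\Sigma_J$.

Let $h(r)=\int_{-\infty}^r\la\rho\ra^{-3/2}d\rho$, which is positive and
bounded, and let $\psi(y)=(R+|y-x|_I)^{-3/2}$. For $s\in\mathcal I$ we have
$W_I(t-s,x-y)\le C\psi\,h'(\varphi)$. Furthermore,
$$\operatorname{div}_{s,y}\bigl(\psi\,h(\varphi)|w|^2X\bigr)
\ge\psi\,h'(\varphi)(X\varphi)|w|^2-C\psi|w||\bar\partial w|
-CR^{-1}\psi|w|^2 .$$
Integrate this over $\mathcal I\times\R^n$. The singularities at $y=0$ and
$y=x$ contribute nothing, because $X$ is bounded. As
$|\mathcal I|\le d\le R$, we find that $\mu$ times the integral in the lemma
is at most
$$C\sup_{s\in\mathcal I}\Bigl(\int\psi|w|^2\,dy
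+dR^{-3/2}\|w\|_2\|\bar\partial w\|_2\Bigr).$$
The first bound in \eqref{3.2} handles the second term. The second bound in
\eqref{3.2} gives
$$\int\psi|w|^2\,dy\le C\sum_{k\ge0}(2^kR)^{-3/2}\min(1,2^kR/S)\,
\|w\|_2\|w\|_*\le\frac{C\,d}{SR^{3/2}}\|w\|_2\|w\|_* .\qedhere$$
\end{proof}

The remaining set is small, whatever the two cones are.

\begin{lemma}\label{tangent}
For $s\in\mathcal I$,
$$\|W_I(t-s,x-\cd)\|_{L^2(\Sigma_J\cap\{|y|\le2c_0S\})}
\le C\bigl(\min(1,\mu)\,d/R\bigr)^{3/2}.$$
\end{lemma}

\begin{proof}
We claim that for each $\rho>0$, the set
$$\Sigma_J\cap\{|y|\le2c_0S\}\cap\{|y-x|_I=\rho\}$$
has diameter at most $C\mu\min(\rho,S)$. Let $y_1,y_2$ belong to it. Write
$y_i=r_i\omega_i$ with $|\omega_i|_J=1$, and put $l=|y_1-y_2|$. The positive
curvature of the unit sphere gives
\begin{align*}
(\nu_J(y_1)-\nu_J(y_2))\cdot(y_1-y_2)
&=r_1(1-\nu_J(\omega_2)\cdot\omega_1)+r_2(1-\nu_J(\omega_1)\cdot\omega_2)\\
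&\ge c(r_1+r_2)|\omega_1-\omega_2|^2 .
\end{align*}
The same inequality holds for $\nu_I$ at the points $y_i-x$. Adding the two,
$$c(r_1+r_2)|\omega_1-\omega_2|^2+c\,l^2/\rho
\le(\nabla\Psi(y_1)-\nabla\Psi(y_2))\cdot(y_1-y_2)\le2\mu l .$$
Hence $l\le C\mu\rho$ and $r_1^2|\omega_1-\omega_2|^2\le C\mu Sl$. By
convexity,
$$|r_1-r_2|=|\Psi(y_1)-\Psi(y_2)|\le\mu l\le C\mu S.$$
So $l\le C\mu S+C(\mu Sl)^{1/2}$, which gives $l\le C\mu S$ and proves the
claim.

The diameter is also trivially $O(\min(\rho,S))$. By the coarea formula, the
square of the norm in the lemma is at most
$$C\int_0^\infty\Bigl(\frac{\min(1,\mu)\min(\rho,S)}{R+\rho}\Bigr)^{n-1}
\la t-s-\rho\ra^{-3}\,d\rho .$$
Since $\min(\rho,S)/(R+\rho)\le d/R\le1$ and $n-1\ge3$, the lemma follows.
\end{proof}

We can now define the norm in which the nonlinearity will be measured. For
$F$ on $[0,T_*]\times\R^n$ vanishing for $t\le1$, let
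\begin{multline*}
\|F\|_Y=\sup_{t\le T_*}t^{3/2-\kappa}\|F(t,\cd)\|_2\\
+\sup_{1\le S\le t\le T_*}\ \sup_{x}\ \frac{t^{3/2}}{S^{1/2-\delta}}
\int_1^S\!\int W(t-s,x-y)|F(s,y)|\,dy\,ds .
\end{multline*}
This norm is monotone in $|F|$, and Lemma \ref{interp} applies to it with
$Z=\partial$. If $\mu$ is large, then $\Sigma_J$ has full measure. Lemma
\ref{tangent} with $S=s$ and $R=1+t-s$ therefore gives
$\|W(t-s,x-\cd)\|_{L^2(|y|\le c_0s)}\le C(s/t)^{3/2}$. By the Schwarz
inequality,
\begin{equation}\label{4.1}
\|F\|_Y\le C\sup_tt^{2+\delta}\|F(t,\cd)\|_2\qquad
\text{if $F=0$ for $|x|>c_0t$.}
\end{equation}

The following is the main estimate of the paper. The factor $t^\kappa$ in
\eqref{4.3} will pay for the loss of derivatives.

\begin{proposition}\label{main}
Let $\Box v=F+G$ on $[0,T_*]\times\R^n$, where $v,F,G$ are smooth and vanish
for $t\le1$, $F=0$ for $|x|>c_0t$, and $G=0$ for $|x|>3$. Put
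$$\A=\sum_{|\alpha|\le2n+1}\Bigl(\|\partial^\alpha F\|_Y
+\sup_tt^{1+\delta}\|\partial^\alpha G(t,\cd)\|_2\Bigr).$$
Then
\begin{gather}
|v|+|v'|\le C\A t^{-1-\delta},\qquad
\|v'(t,\cd)\|_4\le C\A t^{-3/4},\label{4.2}\\
\bigl\|\,t^\kappa\,1_{\{|x|\le c_0t\}}|v'|^2\bigr\|_Y\le C\A^2.\label{4.3}
\end{gather}
\end{proposition}

\begin{proof}
We may assume $\A=1$. Choose $\phi\in C_0^\infty((1/2,2))$ with
$\sum_T\phi(t/T)=1$ for $t\ge1$, where $T=1,2,4,\dots$. Let $v_T$ be the
solution with source $\phi(t/T)(F+G)$ and vanishing data. Then
$v=\sum_Tv_T$, and $v_T(t)=0$ unless $T\le2t$.

Let $w_T$ be one of the half-waves that make up $v_T'$. Its source is
supported where $t\approx T$ and $|x|\le CT$. So Lemma \ref{halfwave} gives
\begin{equation}\label{4.4}
\|w_T(t)\|_2\le CT^{-1/2+\kappa},\qquad \|w_T(t)\|_*\le CT^{1/2+\kappa}.
\end{equation}
Lemma \ref{kernel}, applied to $v_T$ and to $v_T'$, gives
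\begin{equation}\label{4.5}
|v_T|+|v_T'|\le Ct^{-3/2}T^{1/2-\delta}.
\end{equation}
Indeed, for $F$ this is the definition of $Y$ with $S=\min(t,2T)$. The
contribution of $G$ is at most
$$CT^{-1-\delta}\int_{T/2}^{\min(t,2T)}\la t-s\ra^{-3/2}\,ds
\le CT^{-1-\delta}(T/t)^{3/2}.$$
Interpolating between \eqref{4.4} and \eqref{4.5}, we get
$\|v_T'\|_4\le Ct^{-3/4}T^{(\kappa-\delta)/2}$. Since $\kappa<\delta$,
summation over $T\le2t$ proves \eqref{4.2}.

The $L^4$ bound controls the first part of the norm in \eqref{4.3}. For the
second part, fix $I$, $(t,x)$, $R$ and $S$, and consider
$$\Theta=\int_{\mathcal I}\int_{|y|\le c_0s}W_I(t-s,x-y)|v'|^2\,dy\,ds .$$
Outside $\bigcup_J\Sigma_J$, we apply Lemma \ref{trace} and \eqref{4.4} to
each $w_T$, and sum over $T\le4S$ by the triangle inequality in $L^2$. On
$\bigcup_J\Sigma_J$, we use the Schwarz inequality, Lemma \ref{tangent} and
the $L^4$ bound. The result is
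$$\Theta\le C\,dR^{-3/2}\Bigl(\mu^{-1}S^{-1+2\kappa}
+(\mu d)^{3/2}S^{-3/2}\Bigr).$$
The choice $\mu=S^{1/5}d^{-3/5}$ gives
$$\Theta\le CR^{-3/2}d^{8/5}S^{-6/5+2\kappa}.$$

We now sum over dyadic $R$. If $t\ge4S$, only the values $R\approx t$ occur,
and $d\le S$. If $S\le t\le4S$, then $R\le4S$ and
$R^{-3/2}d^{8/5}\le R^{1/10}$. In both cases
$$\int_S^{\min(t,2S)}\!\!\int_{|y|\le c_0s}W_I(t-s,x-y)\,s^\kappa|v'|^2\,dy\,ds
\le Ct^{-3/2}S^{2/5+3\kappa}.$$
Finally, $2/5+3\kappa=2/5+\delta\le1/2-\delta$. Summation over dyadic $S$
proves \eqref{4.3}.
\end{proof}

\section{Boundary Term Estimates}

Fix $\beta\in C^\infty(\R^n)$ with $\beta=0$ for $|x|\le2$ and $\beta=1$ for
$|x|\ge3$. If $\K=\emptyset$, take $\beta\equiv1$ instead. Functions on
$\Omega$ are extended by zero when we take their $Y$ norm. Let
$k=4n+\ell+3$.

\begin{proposition}\label{exterior}
Let $U\in C^\infty([0,T_*]\times\overline\Omega)$ vanish on $\partial\K$, for
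$t\le1$, and for $|x|\ge c_0t$. Put
$$\A=\sum_{|\alpha|\le k}\Bigl(\|\partial^\alpha(\beta\Box U)\|_Y
+\sup_tt^{1+\delta}\|\partial^\alpha\Box U(t,\cd)\|_{L^2(|x|<3)}\Bigr).$$
Then for $|\alpha|\le1$,
$$t^{1+\delta}\|\partial^\alpha U'\|_\infty
+t^{3/4}\|\partial^\alpha U'\|_4\le C\A,\qquad
\bigl\|t^\kappa|\partial^\alpha U'|^2\bigr\|_Y\le C\A^2.$$
\end{proposition}

\begin{proof}
If $\K=\emptyset$, apply Proposition \ref{main} to $\partial^\alpha U$.
Otherwise, let $v_0$ solve $\Box v_0=\beta\Box U$ in $\R^{1+n}$ with vanishing
data. By \eqref{4.2}, applied to the derivatives of $v_0$,
$$|\partial^\alpha v_0|\le C\A t^{-1-\delta},\qquad|\alpha|\le2n+\ell+3.$$
The function $z=U-\beta v_0$ vanishes on $\partial\K$, and
$$\Box z=(1-\beta^2)\Box U-[\Box,\beta]v_0 .$$
The right side is supported in $|x|\le3$, and its derivatives of order at
most $2n+\ell+2$ are $O(\A t^{-1-\delta})$ in $L^2$. We apply \eqref{1.4} to
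$\partial_t^jz$. Since $\sigma\ge1+\delta$, this gives
$$\|\partial_t^jz'(t,\cd)\|_{L^2(|x|<5)}\le C\A t^{-1-\delta},
\qquad j\le2n+2.$$
Poincar\'e's inequality and local elliptic regularity then yield
\begin{equation}\label{5.1}
\sum_{|\alpha|\le2n+3}\|\partial^\alpha U(t,\cd)\|_{L^2(|x|<4)}
\le C\A t^{-1-\delta}.
\end{equation}
Together with Sobolev's inequality, \eqref{4.1} and $\kappa<\delta$, this
proves the asserted bounds in the region $|x|\le3$.

For $|x|\ge3$, the function $U$ agrees with $v=\beta U$, which solves
$\Box v=\beta\Box U+[\Box,\beta]U$ in $\R^{1+n}$. By \eqref{5.1}, we may apply
Proposition \ref{main} to $\partial^\alpha v$, $|\alpha|\le1$, with
$G=\partial^\alpha[\Box,\beta]U$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Take $N\ge n+10k/\kappa$. Let $\chi\in C^\infty(\R)$ vanish on $(-\infty,1]$
and equal $1$ on $[2,\infty)$. Following Keel-Smith-Sogge \cite{KSS2} and
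\cite{MS}, we remove the data by setting
$$U=\eta u,\qquad\eta(t,x)=\chi(t)\,\chi(c_0t/|x|).$$
Then $\Box U=\eta Q+[\Box,\eta]u$, and $U=u$ in the region
$$\mathcal R=\{t\ge2,\ |x|\le2c_1t\}.$$

Suppose that $u$ exists on $[0,T_*]$, $T_*\ge2$, and satisfies \eqref{2.1}
together with
\begin{equation}\label{6.1}
\|t^\kappa\beta\Box U\|_Y\le\eps^{3/4}.
\end{equation}
For small $\eps$ these bounds hold with $T_*=2$, and the quantities involved
depend continuously on $T_*$. We shall show that the three bounds hold with
their right sides halved. By the local theory, this proves global existence.

Lemma \ref{energy} gives $\E_N\le C\eps$, which improves the first bound in
\eqref{2.1}. Next we interpolate between this bound and \eqref{2.2}, using
the equation to express $\partial_t^2u$. This gives
\begin{equation}\label{6.2}
\bigl\|\,|u'|+|u''|\,\bigr\|_{(L^2\cap L^\infty)(|x|>2c_1t)}
\le C\eps t^{-3/2},\qquad t\ge1.
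\end{equation}
For $t\ge2$, the term $[\Box,\eta]u$ is supported in $|x|\ge2c_1t$ and is
bounded by $Ct^{-1}(|u'|+|u|/|x|)$. So \eqref{2.2} and \eqref{6.2} imply
\begin{equation}\label{6.3}
\|(1_{\mathcal R^c}\Box U)(t,\cd)\|_2\le C\eps t^{-3}.
\end{equation}

We claim that the quantity $\A$ in Proposition \ref{exterior} satisfies
\begin{equation}\label{6.4}
\A\le Cb,\qquad\text{where } b=\eps+\|t^\kappa\beta\Box U\|_Y .
\end{equation}
Let $F_T=\phi(t/T)\beta\Box U$, so that $\|F_T\|_Y\le CbT^{-\kappa}$. For
$|\alpha|\le N-1$ we have $\|\partial^\alpha F_T\|_2\le C\eps$, and hence
$\|\partial^\alpha F_T\|_Y\le C\eps T^3$ by \eqref{4.1}. Lemma \ref{interp}
gives
$$\sum_{|\alpha|\le k}\|\partial^\alpha F_T\|_Y
\le Cb\,T^{-\kappa+(3+\kappa)k/(N-1)}\le Cb\,T^{-\kappa/2},$$
and this is summable in $T$.

For the local part of $\A$, we interpolate on
$[t-1,t]\times(\Omega\cap\{|x|<4\})$ between the pointwise bound in
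\eqref{2.1} and the bound $|\partial^\alpha u'|\le C\eps$,
$|\alpha|\le N-n$. This shows that
$|\partial^\alpha u'|\le C\eps^{1/2}t^{-1}$ there for $|\alpha|\le k+1$.
Consequently $|\partial^\alpha\Box U|\le C\eps t^{-2}$ for $|x|<3$ and
$|\alpha|\le k$. This proves \eqref{6.4}.

By \eqref{6.1} and \eqref{6.4}, $\A\le C\eps^{3/4}$. Proposition
\ref{exterior} and \eqref{6.2} now give
$|u'|+|u''|\le C\eps^{3/4}\la t\ra^{-1-\delta}$, which improves the second
bound in \eqref{2.1}.

In $\mathcal R$ we have $|\Box U|=|Q|\le C(|U'|^2+|U''|^2)$. So Proposition
\ref{exterior}, \eqref{6.3} and \eqref{4.1} yield
$$\|t^\kappa\beta\Box U\|_Y\le C\eps^{3/2}+C\eps .$$
This improves \eqref{6.1}, and the solution is global.

The last inequality and \eqref{6.4} show that in fact $\A\le C\eps$. Using
Proposition \ref{exterior} and \eqref{6.2} once more, we obtain the
$L^4$ and $L^\infty$ bounds of the theorem, for $u''$ as well as for $u'$.
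In particular $\|Q\|_2\le C\eps^2\la t\ra^{-3/2}$. The existence of $u_+$ and
the rate of convergence follow from Duhamel's principle and conservation of
the linear energy. \qed

\section{Proof of Theorem \ref{thm2}}

When $n=3$, the waves created at late times need not have small energy, so
the argument of \S4 gives no angular regularity. It turns out that none is
needed. We use the plane wave representation of the solution (see
Lax-Phillips \cite{LP}), with amplitudes that are merely bounded functions of
the direction.

Let $L=t\partial_t+x\cdot\nabla_x$ and $Z=\{\partial,L\}$. Note that
$[\Box,L]=2\Box$. For functions on $\R^3$ define
$$\|h\|_\Pl=\sup_P\int_P|h|\,dS,$$
where the supremum is over all affine planes $P$. For compactly supported $h$
we have $\|h\|_\Pl\le\|\nabla h\|_1$. Below, $\Lambda$ is one of the
$\Lambda_J$, and $0<\theta<1$.

\begin{lemma}\label{atom}
Let $a(\xi)$ be measurable and homogeneous of degree $0$, with $|a|\le1$. Put
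$$z(\tau,x)=\int_{\R^3}e^{i(x\cdot\xi-\tau\Lambda(\xi))}
\frac{a(\xi)\,d\xi}{\Lambda(\xi)(1+\Lambda(\xi)^2)^2}.$$
Then $\|z(\tau,\cd)\|_\infty+\||z(\tau,\cd)|^2\|_\Pl\le
C_\theta\la\tau\ra^{-\theta}$.
\end{lemma}

\begin{proof}
The part of $z$ at dyadic frequency $\lambda$ equals
$\lambda^2\la\lambda\ra^{-4}\tilde z(\lambda\tau,\lambda x)$, where
$$\tilde z(\tau,x)=\int e^{i(x\cdot\xi-\tau\Lambda(\xi))}a(\xi)\,
b(\Lambda(\xi))\,d\xi$$
and $b$ lies in a bounded subset of $C_0^1([1/2,2])$. Since
$\la\lambda\tau\ra\ge\min(1,\lambda)\la\tau\ra$, it is enough to prove the
bounds for $\tilde z$ and sum by the triangle inequality. We may assume
$|\tau|\ge1$.

If a real phase $\Phi$ is homogeneous of degree $1$ in variables $\Xi$, then
$(1+\Xi\cdot\nabla_\Xi)e^{i\Phi}=(1+i\Phi)e^{i\Phi}$. One integration by parts
along rays therefore gains a factor $\la\Phi\ra^{-1}$, and it does not
differentiate factors of degree $0$. In particular,
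$$|\tilde z(\tau,x)|\le C\int_{\Lambda(\omega)=1}
\la x\cdot\omega-\tau\ra^{-1}\,dS(\omega).$$
This is $O(|\tau|^{-1})$ if $|x|\le c|\tau|$ with $c$ small. In the other
case, we use that the Fourier transform of $dS$ is $O(\la\cd\ra^{-1})$. For
unit vectors $e$ and $r\in\R$, this gives
$$\int|e\cdot\omega-r|^{-\theta}\,dS(\omega)
\le C\int|s|^{\theta-1}\la s\ra^{-1}\,ds\le C.$$
Hence $|\tilde z|\le C|x|^{-\theta}\le C|\tau|^{-\theta}$.

For the second bound, choose orthogonal coordinates in which the plane is
$\{x_3=r\}$, and write $\xi=(\xi',\xi_3)$. We apply Plancherel's theorem in
$(x_1,x_2)$ and expand the square. The result is an integral in
$\Xi=(\xi',\xi_3,h)\in\R^4$ with phase
$$\Phi=rh-\tau\bigl(\Lambda(\xi',\xi_3+h)-\Lambda(\xi',\xi_3)\bigr).$$
The integration by parts above gives
$$\int_{x_3=r}|\tilde z|^2\,dS\le C\int_{|\Xi|\le C}|\Phi|^{-\theta}\,d\Xi.$$
By Hypothesis A, $\partial_3^2\Lambda(\xi)\ge c|\xi'|^2|\xi|^{-3}$. So $\Phi$
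is monotone in $\xi_3$, with
$|\partial_{\xi_3}\Phi|\ge c|\tau||h||\xi'|^2$ for $|\Xi|\le C$. The integral
in $\xi_3$ is thus at most $C(|\tau||h||\xi'|^2)^{-\theta}$. This is locally
integrable in $(h,\xi')\in\R\times\R^2$ because $\theta<1$.
\end{proof}

\begin{proposition}\label{three}
Let $\Box v=F$ on $[0,T_*]\times\R^3$, where $v$ and $F$ are smooth and vanish
for $t\le1$ and for large $|x|$. If
$\A=\sum_{|\alpha|\le5}\sup_tt\|Z^\alpha F(t,\cd)\|_\Pl$, then
$$\|v'(t,\cd)\|_\infty\le C_\theta\A t^{-\theta},\qquad
\bigl\||v'(t,\cd)|^2\bigr\|_\Pl\le C_\theta\A^2t^{-\theta}.$$
\end{proposition}

\begin{proof}
It is enough to treat a half-wave $w$ with source $F$. Fix $t$. For
$\Lambda(\omega)=1$, and with $\delta_0$ the Dirac mass, let
$$\mathsf RF(s,r)=\int\delta_0(r-y\cdot\omega)F(s,y)\,dy,\qquad
\F[F](q,\omega)=\int_0^t\mathsf RF(s,s-q)\,ds.$$
Then $|\mathsf RF(s,r)|\le C\|F(s,\cd)\|_\Pl$, and by \eqref{2.3},
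$$\hat w(t,\rho\omega)=m(\omega)e^{-it\rho}\int e^{i\rho q}\F[F](q,\omega)\,dq,
\qquad\rho>0 .$$
We have $\mathsf R(\omega\cdot\nabla F)=|\omega|^2\partial_r\mathsf RF$ and
$\mathsf R(LF)=(s\partial_s+r\partial_r-2)\mathsf RF$. It follows that
\begin{align*}
\partial_q\F[F]&=-|\omega|^{-2}\F[\omega\cdot\nabla F],\\
q\,\partial_q\F[F]&=\F[LF]+3\F[F]-t\,\mathsf RF(t,t-q).
\end{align*}
We apply these identities to $F$ and to its spatial derivatives of order at
most $4$. They show that $V=(1-\partial_q^2)^2\partial_q\F[F]$ satisfies
$$|V(q,\omega)|\le C\A\log(2+t)\,\la q\ra^{-1}.$$
On the other hand,
$$\hat w(t,\rho\omega)=i\int e^{-i(t-q)\rho}\,
\frac{m(\omega)V(q,\omega)}{\rho(1+\rho^2)^2}\,dq .$$
Thus $w(t,\cd)$ is a superposition of functions of the kind in Lemma
\ref{atom}, with $\tau=t-q$. For $0<s<1$ we have
$\int\la q\ra^{-1}\la t-q\ra^{-s}dq\le Ct^{-s}\log(2+t)$. Minkowski's
inequality, with $s=\theta$ and $s=\theta/2$, now gives both bounds up to
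powers of $\log(2+t)$. These may be dropped, since $\theta<1$ is arbitrary.
\end{proof}

We can now prove Theorem \ref{thm2}. Choose $\theta<1$ with
$M(1-\theta)\le1/3$, and a large integer $m$ with $6M/(m-2)\le1/12$. Suppose
that $u$ exists on $[0,T_*]$, where $2\le T_*\le\eps^{-M}$. Let $U=\chi(t)u$
and
$$E=\sum_{|\alpha|\le2m}\sup_{t\le T_*}\|Z^\alpha u'(t,\cd)\|_2,\qquad
N_j=\sum_{|\alpha|\le j}\sup_{t\le T_*}t\,\|Z^\alpha\Box U(t,\cd)\|_\Pl .$$
We assume that $E+N_m\le\eps^{3/4}$, which is true for $T_*=2$ if $\eps$ is
small. By continuity and the local theory, it is enough to deduce that
$E+N_m\le C\eps$.

By the finite propagation speed, $u(t,\cd)$ has compact support. For
$|\alpha|\le2m-1$, Leibniz' rule gives
$\|Z^\alpha\Box U\|_1\le C\eps+CE^2\le C\eps$. Hence
$N_{2m-2}\le C\eps T_*$. Lemma \ref{interp} applies to the norm
$\sup_tt\|\cd\|_\Pl$ on functions that vanish for $t\le1$, and it yields
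$$N_{m+6}\le C\eps^{3/4}T_*^{6/(m-2)}\le C\eps^{2/3}.$$
We apply Proposition \ref{three} to $Z^\alpha U$, $|\alpha|\le m+1$, and use
the local theory for $t\le2$. This gives
\begin{equation}\label{7.1}
\|Z^\alpha u'\|_\infty\le C\eps^{2/3}\la t\ra^{-\theta},\qquad
\bigl\||Z^\alpha u'|^2\bigr\|_\Pl\le C\eps^{4/3}\la t\ra^{-\theta},
\qquad|\alpha|\le m+1 .
\end{equation}
Since $Q$ does not depend on $(t,x)$, we have
$$\sum_{|\alpha|\le m}|Z^\alpha Q|
\le C\sum_{|\alpha|\le m+1}|Z^\alpha u'|^2.$$
So \eqref{7.1} implies $N_m\le C\eps+C\eps^{4/3}T_*^{1-\theta}\le C\eps$.

Finally, let $|\alpha|\le2m$. Each term of $\Box_\gamma Z^\alpha u$ is bounded
by a product of at least two factors $|Z^{\alpha'}u'|$ with $|\alpha'|\le2m$,
and at most one of these has $|\alpha'|>m$. The energy inequality, Gronwall's
inequality and \eqref{7.1} therefore give
$$E\le C\eps\exp\bigl(C\eps^{2/3}T_*^{1-\theta}\bigr)\le C\eps .$$
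This completes the proof. \qed

\end{document}
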